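\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}

\title{Zariski K3 surfaces in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Katsura and Sch\"utt proved that supersingular Kummer surfaces in odd characteristic $p\not\equiv1$ mod $12$ are Zariski. We show that for large $p$ every other Zariski K3 surface is a reduction of one of finitely many K3 surfaces over a number field. In particular, for a set of primes of positive density there is no Zariski K3 surface at all. On the positive side, we extend the theorem of Katsura and Sch\"utt to $p=13$.
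\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$. A K3 surface $X$ over $k$ is \emph{Zariski} if $k(X)$ has a purely inseparable extension of degree $p$ which is purely transcendental over $k$. Such a surface is supersingular: $\NS(X)$ has rank $22$ and discriminant $-p^{2\sigma}$, where $1\le\sigma\le10$ is the Artin invariant \cite{A1}. For odd $p$, the surfaces with $\sigma\le2$ are exactly the supersingular Kummer surfaces. They form a one-dimensional family, and just one of them has $\sigma=1$ (Ogus \cite{O1}).

Supersingular K3 surfaces are expected to be unirational. Shioda \cite{Sh} proved this for Kummer surfaces, and a recent preprint of Zou \cite{Z} covers $\sigma\le9$; see Bragg--Lieblich \cite{BL} for the gap in an earlier general argument. In characteristic $2$ they are even Zariski, by Rudakov--Shafarevich \cite{RS2}. Katsura and Sch\"utt asked whether this persists \cite[Question 1.2]{KS}. We study the following form of their question.

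\begin{question}
Which supersingular K3 surfaces are Zariski?
\end{question}

For odd $p\not\equiv1$ mod $12$, Katsura \cite{K} showed that the surface with $\sigma=1$ is Zariski, and Katsura--Sch\"utt extended this to all supersingular Kummer surfaces \cite[Theorem 1.3]{KS}. They also gave two K3 surfaces over $\Q$ whose reductions are Zariski for $p\equiv2,3$ mod $5$ and for $p\equiv3,5$ mod $7$, respectively. Our main result says that in large characteristic only these two kinds of examples exist.

\begin{thm}\label{main}
There are an integer $p_0$, a number field $L$, and finitely many K3 surfaces $S_1,\dots,S_r$ over $L$, with good reduction above all $p\ge p_0$, such that every Zariski K3 surface $X$ in characteristic $p\ge p_0$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $p\not\equiv1$ mod $12$, and $X$ is a supersingular Kummer surface;
\item[(ii)] $X$ is the reduction of some $S_i$ along a homomorphism $\OO_L\to k$.
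\end{enumerate}
\end{thm}

\begin{thm}\label{none}
\begin{enumerate}
\item[(i)] For a set of primes $p$ of positive density, no K3 surface in characteristic $p$ is Zariski, not even the one with $\sigma=1$.
\item[(ii)] For $p\ge p_0$, the number of Zariski K3 surfaces not covered by \cite[Theorem 1.3]{KS} is finite and bounded independently of $p$.
\end{enumerate}
\end{thm}

Thus the theorem of Katsura and Sch\"utt can be extended to at most finitely many further primes. It does extend to the first one, where \cite[Example 7.8]{KS} gives the case $\sigma=1$.

\begin{thm}\label{thirteen}
In characteristic $13$, all supersingular Kummer surfaces are Zariski.
\end{thm}

We do not compute $p_0$ or the list $S_1,\dots,S_r$. In particular, we leave open whether $13$ is the only such prime.

A Zariski surface carries a foliation with rational quotient. Noether's formula shows that all but boundedly many of its singular points are radial (Section \ref{s:fol}). Too many radial points would produce a connection which cannot exist (Section \ref{s:conn}). The foliation therefore either comes from an elliptic fibration or an abelian surface (Section \ref{s:small}), or lies in a bounded family over $\Z$. In the latter case we apply the classification of complex foliations by McQuillan and Brunella \cite{Mc,B1,B2} (Section \ref{s:zero}). Theorem \ref{thirteen} is proved independently in Section \ref{s:13}.

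Dedekind sums enter as in Urz\'ua's work on root covers \cite{U}, and the volume formula which they approximate appears in L\"u--Tan \cite{LT}. Our splitting lemma adapts Reider's method \cite{R}.

\section{Preliminaries on supersingular K3 surfaces}\label{s:prel}

In Sections \ref{s:prel}--\ref{s:zero} we assume $p\ge29$. The word \emph{bounded} and the symbol $O(\cdot)$ always refer to absolute constants.

Let $X$ be a supersingular K3 surface. An \emph{ADE configuration} is a possibly empty union $\Sigma$ of curves on $X$ with negative definite intersection matrix. It has at most $21$ components, so its discriminant is bounded and prime to $p$. By \cite[Theorem 6.1]{KS},
\begin{equation}\label{rank}
2\le2\sigma\le22-\operatorname{rank}\Sigma .
\end{equation}

Contracting $\Sigma$ gives a surface $\bar X$ whose singularities are formally $\mathbf A^2/G$, with $G\subset\mathrm{SL}_2$ finite of order prime to $p$ \cite{A3}. A differential form with a pole along a divisor keeps a pole in any Galois cover of degree prime to $p$. Hence one-forms on the smooth locus of such a singularity extend to its resolution (cf.\ Wahl \cite{W}). For the same reason, invariant regular forms descend to regular forms on smooth models of quotients by groups of order prime to $p$. Since K3 surfaces have no non-zero one-forms \cite{RS1}, we get
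\begin{equation}\label{forms}
H^0(X\setminus\Sigma,\OO)=k,\qquad H^0(X\setminus\Sigma,\Omega^1)=0.
\end{equation}

\begin{lem}\label{semistable}
For every coherent subsheaf $\mathcal G\subset T_X^{\otimes m}$, the class $-c_1(\mathcal G)$ is pseudo-effective.
\end{lem}

\begin{proof}
Let $f$ be a general fiber of a genus one fibration on $X$; such fibrations exist since $\NS(X)$ has rank at least $5$. As $T_X|_f$ is an extension of $\OO_f$ by $\OO_f$, we have $c_1(\mathcal G)\cdot f\le0$. So it suffices to show that each extremal ray $\mathbf R_{\ge0}h$ of the nef cone is a limit of rays of fiber classes.

If $h^2>0$, then near $h$ the nef cone is cut out by the $(-2)$-curves orthogonal to $h$. By \eqref{rank} there are at most $20$ of them, so $h$ is not extremal. Thus $h^2=0$.

The group $\operatorname{Aut}(X)$ acts on the nef cone with a rational polyhedral fundamental domain \cite[Theorem 6.1]{LM}. Approximate $h$ by ample classes, and write these in terms of translates of the integral generators of this domain. After passing to a subsequence, extremality gives a generator $e$, automorphisms $g_n$ and numbers $c_n>0$ with $c_ng_ne\to h$. If $e^2=0$, then $e$ is a multiple of a fiber class and we are done. Otherwise $c_n\to0$. Fix an ample divisor $H$, and let $h'$ be a limit point of $g_nf/(H\cdot g_nf)$. Since $g_ne\cdot g_nf$ is constant, $h\cdot h'=0$. By the Hodge index theorem, $h'$ is proportional to $h$.
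\end{proof}

Let $\mathcal S$ be the bundle of traceless endomorphisms of $T_X$. It has $c_1=0$ and $\ch_2=-96$. By Lemma \ref{semistable} it is slope semistable for every polarization.

\begin{lem}\label{split}
Let $N$ be a pseudo-effective line bundle with Zariski decomposition $N=P+R$, where $P$ is nef. Let $J\subset\OO_X$ be an ideal of finite colength $z$, and put $c=193+2z-R^2$. If $P^2>2c$, then any extension
\[
0\to\mathcal S\to\mathcal V\to J\otimes N\to0
\]
splits outside finitely many points and a divisor $D\ge0$ with $P\cdot D\le c$.
\end{lem}

\begin{proof}
Let $H=P+\varepsilon H_0$, with $H_0$ ample and $\varepsilon>0$ rational. Filter $\mathcal V$ with torsion-free $H$-stable factors $\mathcal G_i$ of ranks $r_i$ and slopes $\mu_1\ge\mu_2\ge\cdots$. All $\mu_i$ are non-negative, because $\mathcal S$ and $J\otimes N$ are semistable of non-negative slope. Stable sheaves are simple, so Serre duality gives Mukai's inequality
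\[
2r_i^2+2r_i\ch_2(\mathcal G_i)-c_1(\mathcal G_i)^2=\chi(\mathcal G_i,\mathcal G_i)\le2 .
\]
Together with the Hodge index theorem, this yields
\[
P^2-c+1=2\ch_2(\mathcal V)\le\sum_i\frac{c_1(\mathcal G_i)^2}{r_i}
\le\sum_i\frac{r_i\mu_i^2}{H^2}\le\mu_1\frac{N\cdot H}{H^2}.
\]
Both $N\cdot H$ and $H^2$ tend to $P^2$ as $\varepsilon\to0$. For small $\varepsilon$ we obtain
\[
\mu_1>N\cdot H-c>\tfrac12N\cdot H .
\]
Since $r_1\mu_1\le N\cdot H$, the subsheaf $\mathcal G_1$ has rank one. Its slope is positive, so it embeds into $J\otimes N$. Thus $c_1(\mathcal G_1)=N-D$ with $D\ge0$ and $P\cdot D\le H\cdot D<c$, and $\mathcal G_1$ gives the splitting.
\end{proof}

\section{Foliations with rational quotient}\label{s:fol}

A foliation $\F$ on a smooth projective surface $W$ is given by a line bundle $K_\F$ and a section $v$ of $T_W\otimes K_\F$ with isolated zeros, its singular points. The zero scheme has length
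\begin{equation}\label{length}
c_2(W)+K_\F^2-K_W\cdot K_\F .
\end{equation}
We keep the letter $\F$ on all birational models. Blowing up a zero of order $\nu$ replaces $K_\F$ by $K_\F-lE$. Here $l=\nu-1$ if the exceptional curve $E$ is invariant, and $l=\nu$ otherwise. The curve $E$ contains at most $l+2$ singular points, and the length \eqref{length} drops by $l^2+l-1$.

From now on let $\F$ be $p$-closed. We recall some facts from \cite{RS1}. The quotient map $\pi:W\to Y=W/\F$ is purely inseparable of degree $p$, and
\[
\pi^*K_Y=K_W+(p-1)K_\F .
\]
An invariant curve is the pull-back of its image. A singular point with non-nilpotent linear part is called \emph{multiplicative}. At such a point, $\F$ is generated in formal coordinates by $x\partial_x+\lambda y\partial_y$ with $\lambda\in\mathbf F_p^\times$. We call $\lambda$ the \emph{type}; it is defined up to inversion. Points of type $1$ are \emph{radial}. Blowing up a radial point leaves no singular point on the exceptional curve.

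The first assertion of the next lemma is known (cf.\ Giraud \cite{G}). We need the second.

\begin{lem}\label{resolve}
The process of blowing up non-multiplicative singular points terminates. The set of centers with $l=0$ injects into the set of singular points of type $-2$ or $-3$ on the resulting surface.
\end{lem}

\begin{proof}
At a center with $l=0$ we can write $v=(y+A)\partial_x+B\partial_y$ with $A,B\in\mathfrak m^2$. Let $\beta$ be the coefficient of $x^2$ in $B$. The only singular point on the exceptional curve $E$ is the origin of the chart $y=xt$. There
\[
v=x(t+xa)\,\partial_x+(\beta x-t^2+xb)\,\partial_t,
\]
with $a,b$ regular and $b(0)=0$.

If $\beta=0$, this point is a center with $l=1$. In the chart $x=tu$, the field $v/t$ has linear part $-t\partial_t+2u\partial_u$. So $E$ meets the new exceptional curve in a point of type $-2$.

If $\beta\ne0$, the point is again a center with $l=0$, and it is of the kind just treated. So we make three blow-ups, with $l=0,0,1$. In the chart $x=t^2u$, the field $v/t$ has linear part $-t\partial_t+3u\partial_u$. So $E$ meets the last exceptional curve in a point of type $-3$.

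In both cases we have found a point where $E$ meets an exceptional curve with $l=1$. This gives the injection. Finally, the total length at non-multiplicative points drops under each blow-up with $l\ge1$. It also drops under the two sequences above, which raise \eqref{length} by $0$ and $1$ while creating at least one and two multiplicative points, respectively.
\end{proof}

Let $((x))$ be the sawtooth function, and consider the normalized Dedekind sum
\[
d(\lambda)=12\sum_{j\bmod p}((j/p))\,((\lambda j/p)) .
\]
Represent $\lambda$ and its inverse by integers $0<\lambda,\lambda'<p$, and let $p/\lambda=[b_1,\dots,b_m]$ be the Hirzebruch--Jung continued fraction. A classical identity (see \cite{U}) reads
\begin{equation}\label{dedekind}
d(\lambda)=\sum_j(b_j-3)+\frac{\lambda+\lambda'}p .
\end{equation}

\begin{lem}
Suppose that all singular points $x$ of $\F$ on $W$ are multiplicative, of types $\lambda_x$, and that $W/\F$ is rational. Then
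\begin{equation}\label{noether}
12=\frac{(K_W+(p-1)K_\F)^2}p+c_2(W)+\sum_x\Bigl(2-\frac2p-d(\lambda_x)\Bigr).
\end{equation}
\end{lem}

\begin{proof}
The first two terms are $K_Y^2$ and the Euler number of $Y$. The image of a point of type $\lambda$ is the toric singularity $\frac1p(1,\lambda)$. Resolving it adds $m$ to the Euler number and $2-\sum(b_j-2)-(2+\lambda+\lambda')/p$ to $K^2$. Now apply \eqref{dedekind} and Noether's formula on the resolution.
\end{proof}

\begin{prop}\label{radial}
Let $\F$ be a $p$-closed foliation on a K3 surface $X$ with rational quotient. Its zero scheme has length $O(p)$, and the part supported at non-radial points has bounded length.
\end{prop}

\begin{proof}
Let $W\to X$ be given by Lemma \ref{resolve}, with $b$ blow-ups and numbers $l_1,\dots,l_b$. On $W$ we have $c_2(W)=24+b$, $K_W^2=-b$ and $K_W\cdot K_\F=\sum l_i$. Put $\theta=p-1/p$ and $\eta=3-3/p$. Eliminating $K_\F^2$ from \eqref{noether} by means of \eqref{length} gives
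\begin{equation}\label{budget}
\sum_x\bigl(\theta-d(\lambda_x)\bigr)+\sum_{i=1}^b\bigl(\theta(l_i-1)+\eta\bigr)=24p-60+\frac{24}p .
\end{equation}

A radial point and a center with $l=1$ each contribute $\eta>2$. A center with $l\ge2$ contributes at least $(l-1)p/2$. If $\lambda\ne1$, then $m\ge2$. Expanding the determinant $p$ of the chain $[b_1,\dots,b_m]$ in the variables $b_j-2$, we find
\[
p\ge\sum_jj(m+1-j)(b_j-2)\ge2\sum_j(b_j-2)\ge2d(\lambda).
\]
So a non-radial point contributes at least $p/4$. The only negative terms come from centers with $l=0$. We pair each of them with its point of type $-a$, where $a\in\{2,3\}$. Dedekind reciprocity gives $d(a)\ge p/a-4$, so the pair contributes $d(a)+\eta\ge p/4$.

It follows from \eqref{budget} that the $l_i$, the number of centers with $l_i\ne1$, and the number of non-radial points on $W$ are bounded. Moreover $b$ and the number $n$ of all singular points on $W$ are $O(p)$.

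We claim that $b$ is bounded. A non-invariant exceptional curve comes from a center with $l\ge2$, since radial points were not blown up. Each point lies on at most two exceptional curves. So we need only count the invariant exceptional curves $E\subset W$ all of whose singular points are radial. Let $n_E$ be the number of these points, and blow them up. The strict transform of $E$ is invariant and contains no singular point, so it is the pull-back of a Cartier divisor on the quotient. Its self-intersection $E^2-n_E<0$ is therefore divisible by $p$. On the other hand,
\[
\sum_E(n_E-E^2)\le2n+3b=O(p).
\]
This proves the claim.

Consequently the exceptional curves contain boundedly many singular points, and passing from $X$ to $W$ changes \eqref{length} by a bounded amount. Both assertions follow.
\end{proof}

\section{Connections}\label{s:conn}

Let $X$ be a Zariski K3 surface, with $k(X)\subset k(s,t)$ purely inseparable of degree $p$. Then $k(X)^p\subset k(s^p,t^p)\subset k(X)$. The middle field is the field of constants of a $p$-closed foliation $\F$, so $X/\F$ is rational. We fix $\F$, and write $N$ for its canonical bundle on $X$ and $v\in H^0(T_X\otimes N)$ for the defining section. By Lemma \ref{semistable}, $N$ is pseudo-effective. Let
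\[
N=P+R
\]
be its Zariski decomposition.

For a $(-2)$-curve $C$ we have $T_X|_C\cong\OO(2)\oplus\OO(-2)$ and $v|_C\ne0$. Hence
\begin{equation}\label{curve}
N\cdot C\ge-2,\quad\text{and $v$ has at most $N\cdot C+2$ zeros on $C$.}
\end{equation}
The support of $R$ is an ADE configuration, and inverse Cartan matrices have non-negative entries. So the coefficients of $R$ are bounded, and so are their denominators. The zero scheme of $v$ has length $24+N^2$. Proposition \ref{radial} now shows that
\begin{equation}\label{size}
P^2=N^2+O(1)=O(p),\quad\text{and $\F$ has $P^2+O(1)$ radial points.}
\end{equation}

\begin{prop}\label{volume}
The number $P^2$ is bounded.
\end{prop}

\begin{proof}
Suppose that $P^2$ exceeds a sufficiently large absolute constant. By \eqref{size}, $p$ is then large too. We reach a contradiction in three steps.

\medskip\noindent\emph{Step 1: construction of a connection.}
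Let $\omega\ne0$ be a regular two-form on $X$. Let $\mathcal C$ be the sheaf of pairs consisting of a torsion-free connection on $T_X$ preserving $\omega$ and a connection on $N$. Such pairs exist locally: if $\omega=g\,dx_1\wedge dx_2$, take the Christoffel symbols $\Gamma_{ij}^h=(\delta_i^h\partial_jg+\delta_j^h\partial_ig)/3g$.

Two pairs differ by $(\Gamma,\alpha)$, where $\alpha$ is a one-form and $\Gamma$ is a symmetric $T_X$-valued bilinear form with $\operatorname{tr}\Gamma(\cdot,u)=0$ for all $u$. These differences form a bundle of rank $6$. Denote traceless parts by a superscript $0$, and send $(\Gamma,\alpha)$ to the section
\[
u\longmapsto\bigl(\Gamma(\cdot,u)+\alpha(\cdot)u\bigr)^0
\]
of $\mathcal S\otimes\Omega^1_X$. This is an isomorphism of bundles. Indeed, suppose that $\Gamma(w,u)+\alpha(w)u-\frac12\alpha(u)w=0$ for all tangent vectors $u,w$ at a point. Antisymmetrizing gives $\frac32(\alpha(w)u-\alpha(u)w)=0$, so $\alpha$ and $\Gamma$ vanish there.

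Thus $\mathcal C$ is a torsor under $\mathcal S\otimes\Omega_X^1$. It is the preimage of $1$ in an extension
\[
0\to\mathcal S\otimes\Omega_X^1\to\widehat{\mathcal C}\to\OO_X\to0 .
\]
A pair induces a connection $\nabla$ on $T_X\otimes N$. The affine map $\nabla\mapsto(\nabla v)^0$ extends to a linear map $\Psi:\widehat{\mathcal C}\to\mathcal S\otimes N$, whose restriction to $\mathcal S\otimes\Omega_X^1$ is contraction with $v$. By the Koszul complex, this restriction has kernel $\mathcal S\otimes N^{-1}$ and image $I\cdot(\mathcal S\otimes N)$, where $I$ is the ideal of the zero scheme of $v$. We obtain an exact sequence
\[
0\to\mathcal S\otimes N^{-1}\to\ker\Psi\to J\to0,\qquad
J=\{g: g(\nabla v)^0\in I\cdot(\mathcal S\otimes N)\}.
\]

Clearly $I\subset J$. At a radial point, $I$ is the maximal ideal and $(\nabla v)^0$ vanishes, so $J$ is the unit ideal. By Proposition \ref{radial}, the colength of $J$ is bounded. Hence Lemma \ref{split} applies to $\ker\Psi\otimes N$ with bounded $c$. Let $\Sigma$ be the reduced support of $D+R$, and put $U=X\setminus\Sigma$. Then $P\cdot\Sigma\le c$. The splitting gives a section of $\mathcal C$ on $U$ minus finitely many points. It extends to $U$ because $\widehat{\mathcal C}$ is locally free. So on $U$ we have a pair of connections with
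\begin{equation}\label{scalar}
\nabla v=\phi\cdot\mathrm{id},\qquad\phi\in H^0(U,N).
\end{equation}

\medskip\noindent\emph{Step 2: $\Sigma$ is an ADE configuration.}
Otherwise $\Sigma$ contains a curve of non-negative square, or its dual graph contains an extended Dynkin diagram. In either case it supports an effective nef divisor $D'\ne0$ with coefficients at most $6$. If $D'\cdot C>0$ for some component $C$ of $\Sigma$, then $(2D'+C)^2\ge2$. The Hodge index theorem gives $2P^2\le(13c)^2$, contrary to our assumption.

So $D'$ is a multiple of the fiber class $f$ of a genus one fibration whose general fiber lies in $U$. We get $0<N\cdot f=P\cdot f\le6c<p$. This is impossible, because a line bundle with a connection on a smooth complete curve has degree divisible by $p$.

\medskip\noindent\emph{Step 3: the curvature of $N$.}
The numbers $N\cdot C$ for $C\subset\Sigma$ are now bounded. By \eqref{curve} and \eqref{size}, $U$ contains a radial point $x$. Choose \'etale coordinates and a trivialization of $N$ near $x$. The operator $[\nabla_1,\nabla_2]$ acts on $T_X$ by a traceless matrix $\Theta$, and on $N$ by a function $\kappa$. Write $(\Theta+\kappa)v=w_1\partial_1+w_2\partial_2$. Since there is no torsion, \eqref{scalar} gives
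\[
w_1\partial_1+w_2\partial_2=[\nabla_1,\nabla_2]v=(\nabla_1\phi)\partial_2-(\nabla_2\phi)\partial_1 .
\]
Therefore $\kappa\phi=[\nabla_1,\nabla_2]\phi=-\nabla_1w_1-\nabla_2w_2$. At $x$ the field $v$ vanishes and has linear part $\phi(x)\,\mathrm{id}\ne0$. Evaluating there yields
\[
\kappa(x)\phi(x)=-\operatorname{tr}(\Theta+\kappa)(x)\,\phi(x)=-2\kappa(x)\phi(x).
\]
So $\kappa(x)=0$. By \eqref{forms}, the curvature of $N|_U$ is a constant multiple of $\omega$, and hence it vanishes identically.

The local connection forms $\alpha_i$ of $N|_U$ are thus closed. If $\mathsf C$ is the Cartier operator, the forms $\mathsf C\alpha_i-\alpha_i$ glue to a one-form on $U$, which is zero by \eqref{forms}. So the $\alpha_i$ are logarithmic, and $N|_U$ has transition functions which are $p$-th powers. That is, $N\equiv pM$ modulo components of $\Sigma$, for some divisor $M$.

Let a bar denote orthogonal projection to $\Sigma^\perp\otimes\Q$. Then $\bar N^2=N^2+O(1)$, which is positive and $O(p)$. But $\bar N^2=p^2\bar M^2$, and $\bar M^2$ has bounded denominator. This is impossible for large $p$.
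\end{proof}

\section{Elliptic fibrations and abelian surfaces}\label{s:small}

We keep the notation of Section \ref{s:conn} and treat the case $P^2=0$. This is where the congruence modulo $12$ appears.

\begin{prop}\label{notbig}
If $N$ is not big, then $X$ is a Kummer surface. If moreover $p\equiv1$ mod $12$, then $\sigma=1$ and $p$ is inert in $\Q(\sqrt{-2})$ or in $\Q(\sqrt{-5})$.
\end{prop}

\begin{proof}
Put $Y=X/\F$. First suppose $P\ne0$. Then $P$ is proportional to the fiber class $f$ of a genus one fibration $t:X\to\PP^1$, and $N\cdot f=0$. So on the generic fiber $X_\xi$, the section $v(t)$ vanishes everywhere or nowhere.

In the first case $k(Y)=k(X)^p(t)$ is the function field of the Frobenius twist of $X_\xi$. In the second case, the derivation $v/v(t)$ is regular on $X_\xi$ and has $p$-th power zero. It descends $X_\xi$ to a smooth genus one curve over $k(t^p)$ with function field $k(Y)$. In both cases a model of $Y$ has a genus one fibration, and one of the two Jacobian fibrations is a Frobenius pull-back of the other.

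Passing to the Jacobian preserves $\chi(\OO)$ \cite[\S5.3]{CD}. So the minimal discriminants for $X$ and $Y$ have degrees $24$ and $12$. Frobenius multiplies the degree of the $j$-map by $p>24$, so $j$ is constant. Let $\delta_1,\dots,\delta_n$ be the Euler numbers of the singular fibers of $X$. They lie between $2$ and $10$, and they are all even or all divisible by $3$. The corresponding numbers for $Y$ are the residues of $p\delta_i$ modulo $12$ (note that $p^2\equiv1$). These residues are either $\delta_i$ for all $i$, or $12-\delta_i$ for all $i$.

The first possibility contradicts the degrees. Hence $p\not\equiv1$ mod $12$, and $12n=24+12$. The fibers of $X$ then contain an ADE configuration of rank $\sum(\delta_i-2)=18$. By \eqref{rank}, $\sigma\le2$.

Now suppose $P=0$. Let $\Sigma$ be the support of $R$ and $\bar X$ its contraction. On $X\setminus\Sigma$, the bundle $N$ has finite order $m$ prime to $p$. Let $A$ be the normalization of $\bar X$ in the associated cyclic \'etale cover. Its singularities are again of the kind considered in Section \ref{s:prel}. So its minimal resolution has trivial canonical bundle and a non-zero one-form, namely the contraction of $\omega$ with $v$. By the classification of surfaces, this resolution is an abelian surface, and hence equals $A$.

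A generator $\gamma$ of the covering group preserves $\omega$ and multiplies the vector field $v$ by a primitive $m$-th root of unity $\zeta$. Its eigenvalues on $\operatorname{Lie}A$ are therefore $\zeta$ and $\zeta^{-1}$. Since $m>1$, it has a fixed point, which we take as origin. For $0<i<m$ the map $\gamma^i-1$ is an isogeny. So the characteristic polynomial of $\gamma$ is a power of the cyclotomic polynomial $\Phi_m$.

The quotient $A'=A/\F$ is an abelian surface, and $\gamma$ has eigenvalues $\zeta^p,\zeta^{-1}$ on $\operatorname{Lie}A'$. As $A'/\langle\gamma\rangle$ is birational to $Y$, the two-form of $A'$ is not invariant. Thus $p\not\equiv1$ mod $m$. It follows that $m\in\{3,4,6\}$ or $m\in\{5,8,10,12\}$. The $\gamma$-invariant part of the second cohomology of $A$ has dimension $4$ or $2$, respectively. So $\Sigma$ has rank $18$ or $20$, and \eqref{rank} gives $\sigma\le2$ or $\sigma=1$.

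Finally let $p\equiv1$ mod $12$. Then $m\in\{5,8,10\}$ and $\sigma=1$. The characteristic polynomial $\Phi_m$ of $\gamma$ on $H^1_{dR}(A')$ has simple roots, so $\zeta^p\ne\zeta^{-1}$. Hence $p\equiv5$ mod $8$ or $p\equiv\pm2$ mod $5$. As $p\equiv1$ mod $4$, this means that $-2$ or $-5$ is a non-square modulo $p$.
\end{proof}

\section{Passage to characteristic zero}\label{s:zero}

It remains to study the pairs $(X,\F)$ of Section \ref{s:conn} for which $N$ is big. We call them \emph{big pairs}.

\begin{lem}\label{bounded}
There is an absolute integer $e>0$ such that every big pair has a very ample divisor $H$ of bounded degree with $eH-N$ and $eN-H$ effective.
\end{lem}

\begin{proof}
The curves orthogonal to $P$ form an ADE configuration. Let $Q$ be the sum of its positive roots. Then $Q$ is effective, has bounded coefficients, and has degree $-2$ on each of these curves. For any other $(-2)$-curve $C$, the Cauchy--Schwarz inequality in $P^\perp$ gives
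\[
(Q\cdot C)^2\le-Q^2\Bigl(2+\frac{(P\cdot C)^2}{P^2}\Bigr)=O\bigl((P\cdot C)^2\bigr),
\]
since $P$ has bounded denominator. Hence $aP-Q$ is an ample divisor for a fixed, sufficiently large and divisible integer $a$. The divisor $H=3(aP-Q)$ is very ample \cite{SD}.

By Proposition \ref{volume}, the numbers $H^2$, $H\cdot N$ and $N^2$ are bounded. For a fixed, sufficiently large and divisible $e$, Riemann--Roch shows that $eH-N$ and $eN-H=(e-3a)P+eR+3Q$ are effective.
\end{proof}

In particular, $\F$ is generically spanned by a section of $T_X(eH)$. Embedded K3 surfaces of bounded degree with a non-zero section of this bundle are parametrized by a scheme $B$ of finite type over $\Z$. Let $\Xi\subset B$ be the set of points obtained in this way from big pairs, in all characteristics $p\ge29$.

\begin{prop}\label{rigid}
Let $B'\subset B$ be an integral closed subscheme which dominates $\operatorname{Spec}\Z$ and in which $\Xi\cap B'$ is dense. Then the K3 surface over the geometric generic point of $B'$ can be defined over $\bar\Q$.
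\end{prop}

\begin{proof}
Embed the function field of $B'$ into $\C$, and let $(X,\F)$ be the resulting complex foliated K3 surface. We will show that $X$ belongs to a countable set of isomorphism classes which does not depend on the embedding. The point of $(X,H)$ in the moduli space of polarized K3 surfaces then has countably many conjugates, so it is algebraic.

Any finite collection of algebraic data on $X$ spreads out over a finitely generated subring $\mathcal R\subset\C$, with $\operatorname{Spec}\mathcal R\to B'$ dominant. The points above $\Xi$ are dense, and $\mathcal R$ is countable. So there are homomorphisms $h_n:\mathcal R\to k_n$ to algebraically closed fields, lying above $\Xi$, such that each non-zero element of $\mathcal R$ is killed by only finitely many $h_n$. Their characteristics $p_n$ tend to infinity. By semicontinuity, $eN-H$ is effective on $X$. Hence the canonical bundle $N$ of $\F$ on $X$ is big.

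\medskip\noindent\emph{Step 1: $\F$ is not of general type.}
Let $W\to X$ be a relatively minimal model of $\F$ with reduced singularities \cite{B1}. Thus each singular point has non-nilpotent linear part, and its eigenvalue ratio $\lambda$ is not in $\Q_{>0}$. Spread out $W$, its singular points and their eigenvalues. For large $n$, the specialized singular points are multiplicative, of types $\lambda_n=h_n(\lambda)\in\mathbf F_{p_n}^\times$. In particular $\lambda\ne0$.

The number $d(\lambda_n)/p_n$ is the average of $12((x))((y))$ over the subgroup of $(\mathbf R/\Z)^2$ generated by $(1/p_n,\lambda_n/p_n)$. For large $n$, a given character $(i,j)\in\Z^2$ is trivial on this subgroup if and only if $i+j\lambda=0$. By Weyl's criterion, the subgroups equidistribute in the whole torus if $\lambda\notin\Q$. If $\lambda=-a/b$ with coprime $a,b>0$, they equidistribute in the circle $\{(bx,-ax)\}$. Hence $d(\lambda_n)/p_n$ tends to $0$ in the first case, and in the second case to
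\[
-12\int_0^1((ax))((bx))\,dx=-\frac1{ab}.
\]
Dividing \eqref{noether} by $p_n$ and passing to the limit, we find on $W$ that
\begin{equation}\label{limit}
K_\F^2+\sum_{\lambda_x=-a/b}\frac1{ab}=0 .
\end{equation}

Since $W$ is not ruled, $K_\F$ is pseudo-effective on $W$. Let $K_\F=P'+R'$ be its Zariski decomposition. By McQuillan's theorem \cite[Chapter 8]{B1}, $R'$ is supported on disjoint Hirzebruch--Jung chains $C_1,\dots,C_q$ of invariant curves. The curve $C_1$ contains one singular point and has $K_\F\cdot C_1=-1$. Each other $C_j$ contains two and has $K_\F\cdot C_j=0$.

Let $m_j$ be the absolute value of the determinant of the first $j$ curves, with $m_0=1$. Consecutive $m_j$ are coprime. By the Camacho--Sad formula, the $q$ singular points on the chain have ratios $-m_j/m_{j-1}$. The contribution of the chain to $-R'^2$ is
\[
\frac1{[-C_1^2,\dots,-C_q^2]}=\sum_{j=1}^q\frac1{m_{j-1}m_j}.
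\]
So \eqref{limit} gives $P'^2=K_\F^2-R'^2\le0$. That is, $\F$ is not of general type.

\medskip\noindent\emph{Step 2: the classification.}
By McQuillan and Brunella \cite{Mc}, \cite[Chapter 9]{B1}, \cite[\S\S5--9]{B2}, a foliation which is not of general type on a non-ruled complex projective surface is birationally one of the following:
\begin{enumerate}
\item[(a)] the quotient of a linear foliation on an abelian surface by a finite group;
\item[(b)] an elliptic fibration, or a foliation transverse to the general fiber of one;
\item[(c)] an isotrivial fibration of genus at least two;
\item[(d)] a tautological foliation on a compactification of $\Gamma\backslash\mathbf H^2$, where $\mathbf H$ is the upper half plane and $\Gamma\subset\mathrm{PSL}_2(\mathbf R)^2$ is an irreducible lattice, possibly cocompact.
\end{enumerate}

In case (a), the group preserves the two-form, and $X$ is the minimal resolution of the quotient. Then $N$ is torsion outside an ADE configuration. In case (b), the fibration is a morphism on $X$, and $N$ has degree zero on its fibers. Both contradict the bigness of $N$. In case (d), $\Gamma$ is arithmetic \cite{Ma}, which leaves countably many possibilities for $X$.

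\medskip\noindent\emph{Step 3: isotrivial fibrations.}
In case (c), $X$ is birational to $(C_1\times C_2)/G$, where the finite group $G$ acts faithfully on both curves and $\F$ is tangent to $C_2$. Let $a_i(\chi)$ be the multiplicity of the irreducible character $\chi$ in $H^0(C_i,\Omega^1)$. Its multiplicity in $H^1(C_i,\C)$ is $a_i(\chi)+a_i(\bar\chi)$. This sum is invariant under Galois conjugation of $\chi$, since $H^1(C_i,\C)$ is defined over $\Q$. As $p_g(X)=1$, there is a character $\tau$ with $a_1(\bar\tau)=a_2(\tau)=1$.

Spread out these data and specialize to a point above $\Xi$ of large characteristic $p$. There the quotient by $\F$ is birational to $(C_1\times C_2^{(p)})/G$. It is rational, so $C_1\times C_2^{(p)}$ has no non-zero invariant two-form. The Frobenius twist replaces $\chi$ by its Galois conjugate $\chi'(g)=\chi(g^p)$. Therefore
\begin{equation}\label{characters}
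a_1(\bar\chi')\,a_2(\chi)=0\qquad\text{for all }\chi .
\end{equation}

If $a_2(\bar\tau)>0$, then \eqref{characters} for $\tau$ and $\bar\tau$ gives $a_1(\tau')+a_1(\bar\tau')=0$. This contradicts $a_1(\bar\tau)=1$. Likewise, if $a_1(\tau)>0$, choose $\chi$ with $\chi'=\tau$. Then \eqref{characters} gives $a_2(\chi)+a_2(\bar\chi)=0$, which contradicts $a_2(\tau)=1$.

So the $\bar\tau$-isotypic part of $H^1(C_1,\C)$ and the $\tau$-isotypic part of $H^1(C_2,\C)$ are of type $(1,0)$. Both subspaces are defined over $\bar\Q$, and the invariants in their tensor product form the line $H^{2,0}(X)$. Hence this line is defined over $\bar\Q$ in $H^2(X,\Q)\otimes\C$. By the Torelli theorem, only countably many K3 surfaces have this property.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Consider the irreducible components of the closure of $\Xi$. Those which do not dominate $\operatorname{Spec}\Z$ involve only finitely many primes. For each of the others, Proposition \ref{rigid} identifies the geometric generic fiber with the base change of a K3 surface over a number field. This isomorphism spreads out. So over a dense open subset of the component, every geometric fiber of positive characteristic is a reduction of that surface.

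Remove these open subsets from $\Xi$ and repeat. By Noetherian induction, the surfaces of all big pairs in large characteristic are reductions of finitely many K3 surfaces over number fields.

Add to this list the Kummer surfaces $\mathrm{Km}(E\times E)$ for two elliptic curves $E$, with complex multiplication by $\Q(\sqrt{-2})$ and by $\Q(\sqrt{-5})$. At large inert primes they reduce to the surface with $\sigma=1$. By Proposition \ref{notbig}, the theorem now also holds when $N$ is not big. It remains to choose a common field of definition $L$ and to take $p_0$ large. \qed

\subsection{Proof of Theorem \ref{none}}

There are at most $[L:\Q]$ homomorphisms $\OO_L\to k$. This proves (ii), with the bound $r[L:\Q]$.

For (i), let $L'\supset L(\zeta_{12})$ be a number field whose absolute Galois group acts trivially on each $H^2_{\text{\'et}}(S_{i,\bar\Q},\mu_3)$. By Chebotarev's theorem, the primes $p\ge p_0$ which split completely in $L'$ have positive density. They satisfy $p\equiv1$ mod $12$. So a Zariski K3 surface $X$ in such a characteristic is a reduction of some $S_i$. It has a model $X_0$ over $\mathbf F_p$ for which Frobenius acts trivially on $\NS(X)/3\NS(X)$.

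Frobenius has finite order on $\NS(X)$, so it acts trivially by Minkowski's lemma. Thus all of $\NS(X)$, of rank $22$, is defined over $\mathbf F_p$. As Artin observed \cite{A1}, this cannot happen: the Artin--Tate formula \cite{Mi} would give $|\mathrm{Br}(X_0)|\cdot p^{2\sigma}=p$. \qed

\section{Kummer surfaces in characteristic 13}\label{s:13}

Let $p=13$. We put the surface of \cite[Example 7.8]{KS} into a family of quadratic twists. For $(\alpha:\beta)\in\PP^1$ write $\ell=\alpha s-\beta$, and let $X_\ell$ be the elliptic surface
\begin{equation}\label{family}
y^2=x^3+s^5\ell^2x-s\ell^3 .
\end{equation}
Its discriminant is a non-zero constant times $s^2\ell^6(s-3)^{13}$.

\begin{lem}\label{twists}
Every $X_\ell$ is a Zariski K3 surface. If the zero of $\ell$ is not $0$, $3$ or $\infty$, then $\sigma(X_\ell)\le2$.
\end{lem}

\begin{proof}
Regard the coefficients in \eqref{family} as forms of degrees $8$ and $12$. The second vanishes to order at most $4$ at finite points, and the first to order at most $3$ at infinity. So the equation is everywhere minimal, and $X_\ell$ is a K3 surface.

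Put $t=s^{13}$ and $q=\ell^{13}=\alpha^{13}t-\beta^{13}$. Multiplying $x$ and $y$ by the square and the cube of $s^2\ell^6$ turns \eqref{family} into
\[
y^2=x^3+tq^2x-tq^3 .
\]
Over $k(t)$ this defines a rational elliptic surface $Y$. We have $k(X_\ell)^{13}\subset k(Y)\subset k(X_\ell)$, with both extensions of degree $13$. So $k(Y)^{1/13}$ exhibits $X_\ell$ as a Zariski surface.

Under the stated condition, the singular fibers have types $II$, $I_{13}$, $III$ at $0$, $3$, $\infty$, and $I_0^*$ at the zero of $\ell$. Hence $\NS(X_\ell)$ contains the orthogonal sum of a hyperbolic plane and $A_{11}\oplus A_1\oplus D_4$. This lattice has rank $18$ and discriminant prime to $13$. By \cite[Theorem 6.1]{KS}, $\sigma\le2$.
\end{proof}

\subsection{Proof of Theorem \ref{thirteen}}

We use the following results of Ogus \cite{O1,O2}. Let $\Lambda$ be the N\'eron--Severi lattice of a supersingular K3 surface of Artin invariant $\sigma$. Smooth proper families of K3 surfaces marked by $\Lambda$ have period maps to a smooth projective scheme $M_\Lambda$ of dimension $\sigma-1$. The orbit of the period point under $\mathrm O(\Lambda^\vee/\Lambda)$ determines the K3 crystal, and hence the surface. For $\sigma=2$, the scheme $M_\Lambda$ consists of two projective lines which are interchanged by this group, and every supersingular Kummer surface admits a marking.

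Take for $\Lambda$ the N\'eron--Severi lattice of the geometric generic member of \eqref{family}. It is defined over the function field of a smooth connected projective curve $T$ covering the $(\alpha:\beta)$-line. The generic period point extends to a morphism $T\to M_\Lambda$.

All Weierstrass models \eqref{family} have only rational double points. So, locally on $T$ and after finite base change, they have a simultaneous resolution \cite{A2}, to which the marking extends. Hence the value of $T\to M_\Lambda$ at each point is a period point of the corresponding $X_\ell$.

This morphism is not constant. Otherwise all $X_\ell$ would be isomorphic. But a K3 surface has only finitely many elliptic fibrations up to automorphisms \cite{LM}, whereas our $I_0^*$ fiber moves relative to the other three singular fibers.

By Lemma \ref{twists}, $\Lambda$ therefore has Artin invariant $2$, and $T$ maps onto one of the two lines. Thus every supersingular Kummer surface in characteristic $13$ is isomorphic to some $X_\ell$, and so it is Zariski. \qed

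\begin{thebibliography}{99}

\bibitem{A1} M. Artin, Supersingular K3 surfaces, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974), 543--567.

\bibitem{A2} M. Artin, Algebraic construction of Brieskorn's resolutions, J. Algebra 29 (1974), 330--348.

\bibitem{A3} M. Artin, Coverings of the rational double points in characteristic $p$, in: Complex Analysis and Algebraic Geometry, Iwanami Shoten, 1977, 11--22.

\bibitem{BL} D. Bragg and M. Lieblich, Perfect points on curves of genus one and consequences for supersingular K3 surfaces, arXiv:1904.04803.

\bibitem{B1} M. Brunella, Birational Geometry of Foliations, IMPA Monographs 1, Springer, 2015.

\bibitem{B2} M. Brunella, Foliations on complex projective surfaces, arXiv:math/0212082.

\bibitem{CD} F. Cossec and I. Dolgachev, Enriques Surfaces I, Progr. Math. 76, Birkh\"auser, 1989.

\bibitem{G} J. Giraud, Forme normale d'une fonction sur une surface de caract\'eristique positive, Bull. Soc. Math. France 111 (1983), 109--124.

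\bibitem{K} T. Katsura, Generalized Kummer surfaces and their unirationality in characteristic $p$, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 34 (1987), 1--41.

\bibitem{KS} T. Katsura and M. Sch\"utt, Zariski K3 surfaces, arXiv:1710.08661 (numbering as in the version of October 2017).

\bibitem{LM} M. Lieblich and D. Maulik, A note on the cone conjecture for K3 surfaces in positive characteristic, arXiv:1102.3377.

\bibitem{LT} X. L\"u and S. Tan, The Poincar\'e problem for a foliated surface, arXiv:2404.16293.

\bibitem{Ma} G. A. Margulis, Discrete Subgroups of Semisimple Lie Groups, Springer, 1991.

\bibitem{Mc} M. McQuillan, Canonical models of foliations, Pure Appl. Math. Q. 4 (2008), 877--1012.

\bibitem{Mi} J. S. Milne, On a conjecture of Artin and Tate, Ann. of Math. 102 (1975), 517--533.

\bibitem{O1} A. Ogus, Supersingular K3 crystals, Ast\'erisque 64 (1979), 3--86.

\bibitem{O2} A. Ogus, A crystalline Torelli theorem for supersingular K3 surfaces, in: Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983, 361--394.

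\bibitem{R} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, Ann. of Math. 127 (1988), 309--316.

\bibitem{RS1} A. N. Rudakov and I. R. Shafarevich, Inseparable morphisms of algebraic surfaces, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976), 1269--1307.

\bibitem{RS2} A. N. Rudakov and I. R. Shafarevich, Supersingular K3 surfaces over fields of characteristic 2, Izv. Akad. Nauk SSSR Ser. Mat. 42 (1978), 848--869.

\bibitem{SD} B. Saint-Donat, Projective models of K3 surfaces, Amer. J. Math. 96 (1974), 602--639.

\bibitem{Sh} T. Shioda, Some results on unirationality of algebraic surfaces, Math. Ann. 230 (1977), 153--168.

\bibitem{U} G. Urz\'ua, Arrangements of curves and algebraic surfaces, arXiv:0711.0765.

\bibitem{W} J. Wahl, Vanishing theorems for resolutions of surface singularities, Invent. Math. 31 (1975), 17--41.

\bibitem{Z} H. Zou, Rational multisections and unirationality of supersingular K3 surfaces, arXiv:2611.26115.

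\end{thebibliography}

\end{document}
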